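\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\cW}{\overline{\mathbb W}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bo}{\mathbf o}
\newcommand{\be}{\mathbf e}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}

\title[Stationary measures of non-intersecting polymers]{The stationary measures of non-intersecting continuum directed polymers}
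\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $n$ non-intersecting continuum directed polymers in a common space-time white noise. We prove that the extremal stationary measures of their partition function, modulo constants, are exactly the laws of the $n$-path O'Connell--Yor partition function of $n$ independent Brownian motions with drifts. No growth, moment, or translation invariance assumption is made. We also prove that ratios of point-to-point partition functions converge almost surely to these stationary states for every choice of asymptotic directions, distinct or not. This establishes two conjectures of Barraquand and Le Doussal. A one force--one solution principle for general initial conditions follows. The proofs combine total positivity of the Green's function of the stochastic heat equation with Cameron--Martin shifts of the noise in the distant past.
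\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\xi$ be space-time white noise on $\R^2$ and let $Z(t,x|s,y)$ solve the stochastic heat equation
\begin{equation}\label{eq:SHE}
\partial_t Z=\tfrac12\partial_{xx}Z+Z\xi,\qquad Z(s,x|s,y)=\delta(x-y).
\end{equation}
This is the partition function of the continuum directed polymer \cite{AKQ}, and $\log Z$ solves the Kardar--Parisi--Zhang (KPZ) equation. Brownian motions with drift are stationary for the KPZ equation modulo additive constants \cite{BG}. They attract other solutions \cite{JRS}, and they are the only extremal stationary measures \cite{JRS,DS}. The subject of this paper is the corresponding theory for several polymers that are not allowed to meet.

Fix $n\ge1$. Let $\W=\{\bx\in\R^n:x_1<\dots<x_n\}$ be the Weyl chamber and $\cW$ its closure. The partition function of $n$ non-intersecting polymers is the Karlin--McGregor determinant \cite{KM,OW}
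\begin{equation}\label{eq:K}
K(t,\bx|s,\by)=\det\big[Z(t,x_i|s,y_j)\big]_{i,j=1}^n,\qquad s<t,\quad \bx,\by\in\W.
\end{equation}
The operators
\[
K_{s,t}\Phi(\bx)=\int_{\W}K(t,\bx|s,\by)\Phi(\by)\,d\by
\]
define the solution of
\begin{equation}\label{eq:nSHE}
\partial_t\Phi=\tfrac12\Delta\Phi+\Phi\sum_{i=1}^n\xi(t,x_i)\quad\text{in }\W,\qquad \Phi=0\quad\text{on }\partial\W.
\end{equation}

The candidate stationary states are built from the semi-discrete polymer of O'Connell and Yor \cite{OY}. For continuous $Y_1,\dots,Y_n:\R\to\R$, set $O_1(x;Y_1)=e^{Y_1(x)}$ and, for $n\ge2$,
\begin{equation}\label{eq:O}
O_n(\bx;Y_1,\dots,Y_n)=e^{\sum_iY_1(x_i)}\int_{\bw\prec\bx}e^{-\sum_iY_1(w_i)}\,O_{n-1}(\bw;Y_2,\dots,Y_n)\,d\bw,
\end{equation}
where $\bw\prec\bx$ means $x_1<w_1<x_2<\dots<w_{n-1}<x_n$. Put $\bo=(1,2,\dots,n)$. For $\lambda\in\cW$, denote by $P_\lambda$ the law of the function
\[
\bx\mapsto O_n(\bx;Y_1,\dots,Y_n)/O_n(\bo;Y_1,\dots,Y_n)
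\]
when the $Y_i$ are independent two-sided standard Brownian motions with drifts $\lambda_i$.

Barraquand and Le Doussal \cite{BLD} introduced these laws. By taking a formal continuum limit of exact results for the log-gamma polymer, they identified $P_0$ as the long-time limit of \eqref{eq:nSHE}. In \cite[Section 1.5.2]{BLD} they made two conjectures. The first is that polymers arriving from directions $\lambda_1\le\dots\le\lambda_n$ have limiting partition function ratios with law $P_\lambda$. The second is that the $P_\lambda$ are all of the extremal stationary measures of \eqref{eq:nSHE}.

\subsection{Summary of main results}
\begin{enumerate}[label=(\roman*)]
\item For each $\lambda\in\cW$, ratios of \eqref{eq:K} converge almost surely as the initial time $r$ tends to $-\infty$ with $\by/|r|\to\lambda$. The limit is a solution $B^\lambda$ of \eqref{eq:nSHE}, defined for all time, whose normalized time marginals have law $P_\lambda$. This proves the first conjecture. See Theorem \ref{thm:bus}.
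\item Every stationary measure of \eqref{eq:nSHE} is a unique mixture of the $P_\lambda$. This proves the second conjecture. See Theorem \ref{thm:class}.
\item If the logarithm of an initial condition grows like a $1$-homogeneous function $\varphi$, then the solution started in the distant past converges almost surely to $B^\lambda$, where $\lambda$ maximizes $\varphi(\bv)-|\bv|^2/2$ over $\cW$. The maximizer is assumed to be unique. See Theorem \ref{thm:basin}.
\end{enumerate}

\subsection{Methods}
When the directions are distinct, the limit in (i) is the determinant of $n$ single-path Busemann functions. When two directions agree, that determinant vanishes identically and the single-path limits no longer identify the ratio. We work instead with the linear span of the columns of \eqref{eq:K}, in the basis that interpolates at $\bo$. By total positivity, the value of each basis function at each point is monotone in $\by$. This traps the basis between two bases with distinct directions, and it also supplies the domination needed to pass to the limit in the evolution.

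For (ii), a stationary measure gives a solution defined for all time, and hence a polymer measure on $n$ paths running backward to time $-\infty$. The paths have a vector of asymptotic directions $\Lambda$, whose quenched law $\pi$ may a priori be any measure on $\cW$. We add to the noise a deterministic function of size $1/T$, supported on times in $(-2T,-T)$, that depends on position only through direction. Its $L^2$ norm does not depend on $T$, and as $T\to\infty$ it changes the law of $\pi$ by a vanishing amount. On the other hand, it multiplies $\pi$ by a fixed exponential weight. These two facts are compatible only if $\pi$ is a point mass.

\subsection{Related work}
The multi-path partition function in white noise was introduced by O'Connell and Warren \cite{OW} and studied further by Lun and Warren \cite{LW}. We use the jointly continuous version of $Z$ constructed in \cite{AJRS}, along with the growth bounds and strict total positivity proved there; see also \cite{LW} for the last property. The other inputs are the single-path Busemann limits and shape theorem of Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS}, and the joint law of Busemann functions found by Groathouse, Rassoul-Agha, Sepp\"al\"ainen, and Sorensen \cite{GRSS}. For distinct directions, the limit in (i) follows quickly from these two papers, as recorded in Lemma \ref{lem:D}. At zero temperature, multi-path Busemann functions of the directed landscape were studied by Dauvergne and Vir\'ag \cite{DV}.

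For $n=1$, statement (ii) was reduced in \cite{JRS} to the exclusion of V-shaped profiles. Dunlap and Sorensen \cite{DS} excluded these by analyzing the fluctuations of a viscous shock. For larger $n$, one must rule out arbitrary mixtures over an $(n-1)$-dimensional set of directions with the same free energy. Our argument does this without estimating any fluctuations, and for $n=1$ it gives another proof of the result of \cite{DS}.

Squeezing ratios of partition functions by monotonicity, and obtaining asymptotic directions from a reverse martingale, are established techniques for a single polymer; see \cite{BL,JR,JRS}. The dyadic perturbations of the noise are in the spirit of the logarithmic fluctuation bounds of Newman and Piza \cite{NP} and Chatterjee \cite{Cha}.

\subsection{Organization of the paper}
Section \ref{sec:setting} lists the results that we quote and states our theorems. Section \ref{sec:bus} proves the Busemann limits. Section \ref{sec:class} classifies the stationary measures, and Section \ref{sec:basin} treats general initial conditions.

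\section{Setting and results}\label{sec:setting}

\subsection{Setting}
Inequalities between vectors are coordinatewise, $\be_1,\dots,\be_n$ is the standard basis of $\R^n$, and $\rho(t,x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. Constants $C$ may be random and may change from line to line.

For fixed arguments, $Z(t,x|s,y)$ is given by its Wiener chaos series. It depends only on the noise in the time interval $(s,t)$, has mean $\rho(t-s,x-y)$ and finite moments of all orders, and is covariant under translations of the noise.

\begin{proposition}[\cite{AJRS}]\label{prop:Z}
There is a version of $Z$ for which the following hold almost surely.
\begin{enumerate}[label={\rm(Z\arabic*)}]
\item $Z$ is positive and jointly continuous on $\{s<t\}$, and for all $s<r<t$ and all $x,y$,
\[
Z(t,x|s,y)=\int_\R Z(t,x|r,z)Z(r,z|s,y)\,dz.
\]
\item For every $T>0$ there is $C<\infty$ such that, for all $-T\le s<t\le T$ and $x,y\in\R$,
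\[
\frac{C^{-1}}{1+x^4+y^4}\le\frac{Z(t,x|s,y)}{\rho(t-s,x-y)}\le C(1+x^4+y^4).
\]
\item For all $m\ge1$, $s<t$, $x_1<\dots<x_m$, and $y_1<\dots<y_m$, we have $\det[Z(t,x_i|s,y_j)]>0$.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{JRS,GRSS}]\label{prop:u}
There are positive continuous random functions $u^a$ on $\R^2$, indexed by $a\in\Q$, with the following properties.
\begin{enumerate}[label={\rm(U\arabic*)}]
\item {\rm\cite{JRS}} Almost surely, for all $a\in\Q$ and $(t,x)\in\R^2$,
\[
\frac{Z(t,x|r,y)}{Z(0,0|r,y)}\to u^a(t,x)\qquad\text{as }r\to-\infty\text{ and }y/|r|\to a,
\]
and $u^a(t,x)=\int_\R Z(t,x|s,z)u^a(s,z)\,dz$ for all $s<t$.
\item {\rm\cite{GRSS}} Let $s\in\R$ and let $\alpha_1<\dots<\alpha_n$ be rational. Let $Y_1,\dots,Y_n$ be independent two-sided standard Brownian motions with drifts $\alpha_1,\dots,\alpha_n$, and set $\phi_1=e^{Y_1}$ and
\[
\phi_j(x)=e^{Y_1(x)}\int_{w_{j-1}<\dots<w_1<x}\ \prod_{i=1}^{j-1}e^{Y_{i+1}(w_i)-Y_i(w_i)}\,dw_i,\qquad 2\le j\le n.
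\]
Then $\big(u^{\alpha_j}(s,\cdot)/u^{\alpha_j}(s,0)\big)_{j\le n}$ has the same law as $\big(\phi_j/\phi_j(0)\big)_{j\le n}$.
\item {\rm\cite{JRS}} Almost surely, for all $t\in\R$ and $L>0$, as $r\to-\infty$,
\[
\sup_{|y|\le L|r|}\Big|\log Z(t,0|r,y)+\frac{|r|}{24}+\frac{y^2}{2|r|}\Big|=o(|r|).
\]
\end{enumerate}
\end{proposition}

By (U2) with one slope, $\log u^a(s,\cdot)-\log u^a(s,0)$ is a Brownian motion with drift $a$. Hence, almost surely,
\begin{gather}
\log u^a(s,x)=ax+o(|x|)\quad\text{as }|x|\to\infty,\qquad\text{for all }a\in\Q,\ s\in\Z,\label{eq:slope}\\
\sup_{a\in\Z}\frac{u^a(0,n+1)}{u^a(0,n)}=\sup_{a\in\Z}\frac{u^a(0,0)}{u^a(0,1)}=\infty.\label{eq:unbdd}
\end{gather}
Let $\Omega_0$ be a full probability event, measurable with respect to $\xi$, on which (Z1)--(Z3), (U1), (U3), \eqref{eq:slope}, and \eqref{eq:unbdd} hold.

We will repeatedly use the Cauchy--Binet--Andr\'eief identity: whenever the integrals on the left converge absolutely,
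\begin{equation}\label{eq:CB}
\det\Big[\int_\R Z(t,x_i|s,z)f_j(z)\,dz\Big]=\int_\W K(t,\bx|s,\bz)\det[f_j(z_i)]\,d\bz.
\end{equation}
In particular, on $\Omega_0$ the kernel $K$ is positive and satisfies the Chapman--Kolmogorov equation on $\W$.

\subsection{Busemann limits}

\begin{theorem}\label{thm:bus}
For each $\lambda\in\cW$ there are an event $\Omega_\lambda$ of probability one and a positive continuous random function $B^\lambda$ on $\R\times\W$ with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item {\rm(Convergence)} On $\Omega_\lambda$, for all sequences $r_k\to-\infty$ and $\by^k\in\W$ with $\by^k/|r_k|\to\lambda$,
\[
\frac{K(t,\bx|r_k,\by^k)}{K(0,\bo|r_k,\by^k)}\longrightarrow B^\lambda(t,\bx),
\]
locally uniformly in $(t,\bx)\in\R\times\W$.
\item {\rm(Evolution)} On $\Omega_\lambda$, $B^\lambda(t,\cdot)=K_{s,t}B^\lambda(s,\cdot)$ for all $s<t$.
\item {\rm(Law)} For each $t$, the function $B^\lambda(t,\cdot)/B^\lambda(t,\bo)$ is measurable with respect to the noise before time $t$ and has law $P_\lambda$.
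\end{enumerate}
\end{theorem}

The dependence of the event on $\lambda$ cannot be removed, since exceptional directions exist already for $n=1$ \cite{GRSS}.

\subsection{Stationary measures}
Let $\cX$ be the Polish space of continuous functions $\Phi:\W\to(0,\infty)$ with $\Phi(\bo)=1$, under locally uniform convergence. A probability measure $\nu$ on $\cX$ is called \emph{stationary} if the following holds when $\Phi$ has law $\nu$ and is independent of $\xi$: the function $K_{0,1}\Phi$ is almost surely finite and continuous, and $K_{0,1}\Phi/K_{0,1}\Phi(\bo)$ has law $\nu$. Invariance is required here only for the time-one map.

\begin{theorem}\label{thm:class}
A probability measure $\nu$ on $\cX$ is stationary if and only if
\[
\nu=\int_{\cW}P_\lambda\,\mathfrak m(d\lambda)
\]
for a probability measure $\mathfrak m$ on $\cW$. In that case $\mathfrak m$ is unique and $\nu$ is invariant under the evolution for all positive times. The extremal stationary measures are exactly the $P_\lambda$, $\lambda\in\cW$, and they are mutually singular.
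\end{theorem}

\subsection{Basins of attraction}
Let $\varphi:\cW\to\R$ be continuous, with $\varphi(R\bv)=R\varphi(\bv)$ for $R\ge0$. We say that a Borel function $f:\W\to[0,\infty)$ has \emph{growth $\varphi$} if
\begin{align}
\sup_{\by\in\W}f(\by)e^{-\varphi(\by)-\varepsilon|\by|}&<\infty&&\text{for all }\varepsilon>0,\label{eq:fup}\\
\liminf_{R\to\infty}\frac1R\log\int_{R\bv+[0,1]^n}f(\by)\,d\by&\ge\varphi(\bv)&&\text{for all }\bv\in\W.\label{eq:flow}
\end{align}

\begin{theorem}\label{thm:basin}
Fix $\lambda\in\cW$. Almost surely, the following holds simultaneously for all $\varphi$ such that $\lambda$ is the unique maximizer of $\varphi(\bv)-|\bv|^2/2$ on $\cW$, and all $f$ with growth $\varphi$:
\[
\lim_{r\to-\infty}\frac{K_{r,t}f(\bx)}{K_{r,0}f(\bo)}=B^\lambda(t,\bx),
\]
locally uniformly in $(t,\bx)\in\R\times\W$. Consequently, for each such deterministic $f$, the law of $K_{0,t}f/K_{0,t}f(\bo)$ converges to $P_\lambda$ as $t\to\infty$.
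\end{theorem}

\begin{remark}
If $f(\by)=e^{\mathbf a\cdot\by}$ with $\mathbf a\in\R^n$, then $\lambda$ is the Euclidean projection of $\mathbf a$ onto $\cW$. For example, when $n=2$ and $a_1>a_2$, both coordinates of $\lambda$ equal $(a_1+a_2)/2$. Coinciding directions are therefore selected by an open set of slopes.
\end{remark}

\section{Total positivity and Busemann limits}\label{sec:bus}

Throughout this section we work on $\Omega_0$.

\subsection{Comparison inequalities}
The first lemma is a standard consequence of total positivity; see \cite{Kar} for background.

\begin{lemma}\label{lem:mono}
Let $s<t$ and let $\bx\le\bx'$ be points of $\W$. Then $K(t,\bx'|s,\by)/K(t,\bx|s,\by)$ is nondecreasing in $\by\in\W$.
\end{lemma}

\begin{proof}
Let $\by\le\by'$ and omit the time arguments. We must show that
\begin{equation}\label{eq:tp2}
\frac{K(\bx|\by)K(\bx'|\by')}{K(\bx|\by')K(\bx'|\by)}\ge1.
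\end{equation}
The points $(x_1,\dots,x_k,x'_{k+1},\dots,x'_n)$, $0\le k\le n$, lie in $\W$ and connect $\bx$ to $\bx'$. The same holds for $\by$ and $\by'$. The left side of \eqref{eq:tp2} factors along these two chains, so we may assume that $\bx,\bx'$ differ only in coordinate $i$ and that $\by,\by'$ differ only in coordinate $j$.

Let $A$ be the matrix of values of $Z$ whose rows are indexed by the $n+1$ increasing points $x_1,\dots,x_i,x_i',x_{i+1},\dots,x_n$, and whose columns are indexed similarly. Let $A'$ be $A$ with the rows $x_i,x_i'$ and the columns $y_j,y_j'$ deleted. The Desnanot--Jacobi identity gives
\[
K(\bx|\by)K(\bx'|\by')-K(\bx|\by')K(\bx'|\by)=\det A\,\det A',
\]
where an empty determinant equals $1$. This is positive by (Z3).
\end{proof}

\begin{lemma}\label{lem:edge}
For $s<t$ and $\bx,\by\in\W$,
\[
\frac{K(t,\bx+\be_n|s,\by)}{K(t,\bx|s,\by)}\ge\frac{Z(t,x_n+1|s,y_n)}{Z(t,x_n|s,y_n)},\qquad
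\frac{K(t,\bx-\be_1|s,\by)}{K(t,\bx|s,\by)}\ge\frac{Z(t,x_1-1|s,y_1)}{Z(t,x_1|s,y_1)}.
\]
\end{lemma}

\begin{proof}
For $n=1$ these are equalities. For $n\ge2$, let $y_1$ decrease to $-\infty$. By Lemma \ref{lem:mono}, this can only decrease the first ratio. By (Z2), $Z(t,x|s,y_1)/Z(t,x_1|s,y_1)\to0$ for every $x>x_1$. Expanding both determinants along their first column, we find that the limit is the corresponding ratio for $(x_2,\dots,x_n)$ and $(y_2,\dots,y_n)$. The first inequality follows by induction. For the second, let $y_n$ increase to $\infty$.
\end{proof}

\subsection{Distinct directions}
For $\alpha\in\W\cap\Q^n$, define
\[
D^\alpha(t,\bx)=\det\big[u^{\alpha_j}(t,x_i)\big]_{i,j=1}^n.
\]
By (U1),
\begin{equation}\label{eq:Dlim}
\frac{K(t,\bx|r,\by)}{\prod_jZ(0,0|r,y_j)}\to D^\alpha(t,\bx)\qquad\text{as }r\to-\infty\text{ and }\by/|r|\to\alpha.
\end{equation}

\begin{lemma}\label{lem:D}
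Let $\alpha\in\W\cap\Q^n$ and $s\in\Z$.
\begin{enumerate}[label={\rm(\roman*)}]
\item $D^\alpha>0$ on $\R\times\W$, and $R^{-1}\log D^\alpha(s,\bo+R\bv)\to\alpha\cdot\bv$ as $R\to\infty$, for all $\bv\in\W$.
\item $D^\alpha(s,\cdot)/D^\alpha(s,\bo)$ has law $P_\alpha$.
\end{enumerate}
Moreover, $\lambda\mapsto P_\lambda$ is weakly continuous on $\cW$.
\end{lemma}

\begin{proof}
By \eqref{eq:slope}, the term of $D^\alpha(s,\bo+R\bv)$ corresponding to a permutation $\sigma$ has absolute value $\exp(R\sum_i\alpha_{\sigma(i)}v_i+o(R))$. Both $\alpha$ and $\bv$ are strictly increasing, so the identity permutation strictly dominates. This gives the limit in (i). By \eqref{eq:Dlim}, $D^\alpha(s,\cdot)$ is nonnegative. It is continuous, and we have just seen that it is not identically zero. Hence (U1) and \eqref{eq:CB} give $D^\alpha(t,\cdot)=K_{s,t}D^\alpha(s,\cdot)>0$ for $t>s$. Since $s\in\Z$ is arbitrary, (i) follows.

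For (ii), by (U2) it is enough to show that $\det[\phi_j(x_i)]=O_n(\bx;Y_1,\dots,Y_n)$. Let $\psi_1,\dots,\psi_{n-1}$ be the functions in (U2) built from $Y_2,\dots,Y_n$, so that
\[
\phi_{j+1}(x)=e^{Y_1(x)}\int_{-\infty}^xe^{-Y_1(w)}\psi_j(w)\,dw.
\]
Factor $e^{Y_1(x_i)}$ out of row $i$ and take differences of consecutive rows. This gives
\begin{align*}
\det[\phi_j(x_i)]&=e^{\sum_iY_1(x_i)}\det\Big[\int_{x_i}^{x_{i+1}}e^{-Y_1}\psi_j\Big]_{i,j=1}^{n-1}\\
&=e^{\sum_iY_1(x_i)}\int_{\bw\prec\bx}e^{-\sum_iY_1(w_i)}\det[\psi_j(w_i)]\,d\bw,
\end{align*}
which is the recursion \eqref{eq:O}.

Finally, \eqref{eq:O} involves only integrals over bounded sets, so it is continuous under locally uniform convergence of the $Y_i$. Adding the drifts $\lambda_i$ to fixed Brownian motions shows that $P_\lambda$ is continuous in $\lambda$.
\end{proof}

For $\lambda\in\cW$ and $m\in\N$, define $\alpha^m=\alpha^m(\lambda)$ and $\gamma^m=\gamma^m(\lambda)$ by
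\[
\alpha^m_i=2^{-m}\big(\lfloor2^m\lambda_i\rfloor-(n+1-i)\big),\qquad\gamma^m_i=2^{-m}\big(\lceil2^m\lambda_i\rceil+i\big).
\]
These points lie in $\W\cap\Q^n$ and are Borel functions of $\lambda$. They satisfy $\alpha_i^m<\lambda_i<\gamma_i^m$, $\alpha^m\uparrow\lambda$, and $\gamma^m\downarrow\lambda$. If $r_k\to-\infty$ and $\by^k/|r_k|\to\lambda$, then for each $m$,
\begin{equation}\label{eq:trap}
|r_k|\alpha^m\le\by^k\le|r_k|\gamma^m\qquad\text{for all large }k.
\end{equation}
The next lemma holds on $\Omega_0$ for all $\lambda$ at once.

\begin{lemma}\label{lem:read}
Suppose that $r_k\to-\infty$, that $\by^k\in\W$ satisfy $\by^k/|r_k|\to\lambda\in\cW$, and that
\[
M(\bx)=\lim_{k\to\infty}\frac{K(0,\bx|r_k,\by^k)}{K(0,\bo|r_k,\by^k)}
\]
exists for all $\bx\in\W\cap\Z^n$. Then for all $\bv\in\W\cap\N^n$, as $R\to\infty$ through the integers,
\[
R^{-1}\log M(\bo+R\bv)\to\lambda\cdot\bv.
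\]
In particular, $M$ determines $\lambda$.
\end{lemma}

\begin{proof}
For $\bx=\bo+R\bv\ge\bo$, Lemma \ref{lem:mono}, \eqref{eq:trap}, and \eqref{eq:Dlim} give
\[
\frac{D^{\alpha^m}(0,\bx)}{D^{\alpha^m}(0,\bo)}\le M(\bx)\le\frac{D^{\gamma^m}(0,\bx)}{D^{\gamma^m}(0,\bo)}.
\]
Apply Lemma \ref{lem:D}(i) and then let $m\to\infty$. The last claim holds because $\W\cap\N^n$ spans $\R^n$.
\end{proof}

\subsection{The interpolating basis}
Fix $s\in\Z$. For $r<s$ and $\by\in\W$, let $c_1^{r,\by},\dots,c_n^{r,\by}$ be the linear combinations of the functions $Z(\cdot,\cdot|r,y_j)$ determined by
\[
c_\ell^{r,\by}(s,o_i)=\mathbf 1_{\{i=\ell\}},\qquad 1\le i,\ell\le n.
\]
They exist and are unique because $K(s,\bo|r,\by)>0$. For $\alpha\in\W\cap\Q^n$, define $c_\ell^\alpha$ in the same way from the functions $u^{\alpha_j}$. We suppress the dependence on $s$. Then
\begin{equation}\label{eq:detc}
\det\big[c_\ell^{r,\by}(t,x_i)\big]=\frac{K(t,\bx|r,\by)}{K(s,\bo|r,\by)},\qquad\det\big[c_\ell^\alpha(t,x_i)\big]=\frac{D^\alpha(t,\bx)}{D^\alpha(s,\bo)}.
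\end{equation}
Each of these basis functions satisfies $c(t,x)=\int Z(t,x|s,z)c(s,z)\,dz$ for $t>s$.

For $b>0$, put $\|f\|_b=\int_\R|f(z)|e^{-bz^2}\,dz$.

\begin{lemma}\label{lem:basis}
Let $1\le\ell\le n$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For each $z\in\R$ there is a deterministic sign $\epsilon=\epsilon(\ell,z)$ such that $\epsilon\,c_\ell^{r,\by}(s,z)$ is nondecreasing in $\by\in\W$, and $\epsilon\,c_\ell^\alpha(s,z)$ is nondecreasing in $\alpha\in\W\cap\Q^n$.
\item For $\alpha\in\W\cap\Q^n$ and $b>0$, we have $\|c_\ell^\alpha(s,\cdot)\|_b<\infty$ and
\[
\lim_{r\to-\infty}\big\|c_\ell^{r,|r|\alpha}(s,\cdot)-c_\ell^\alpha(s,\cdot)\big\|_b=0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $z$ is a coordinate of $\bo$, the values in (i) are constant. Otherwise, replace $o_\ell$ by $z$ and sort the result to obtain $\bx\in\W$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
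c_\ell^{r,\by}(s,z)=\pm\frac{K(s,\bx|r,\by)}{K(s,\bo|r,\by)},\qquad c_\ell^\alpha(s,z)=\pm\frac{D^\alpha(s,\bx)}{D^\alpha(s,\bo)},
\end{equation}
where the sign is that of the sorting permutation. We have $\bx\ge\bo$ if $z>o_\ell$, and $\bx\le\bo$ if $z<o_\ell$. Thus (i) follows from Lemma \ref{lem:mono} and \eqref{eq:Dlim}.

For (ii), let $a\in\Q$ and $f_r=Z(s,\cdot|r,a|r|)/Z(0,0|r,a|r|)$. By (U1), $f_r\to u^a(s,\cdot)$ pointwise. By (Z1) and (U1), for each $t>s$,
\[
\int_\R Z(t,0|s,z)f_r(z)\,dz\to u^a(t,0)=\int_\R Z(t,0|s,z)u^a(s,z)\,dz.
\]
Scheff\'e's lemma gives convergence in $L^1(Z(t,0|s,z)\,dz)$. If $t-s>1/b$, then $e^{-bz^2}\le CZ(t,0|s,z)$ by (Z2), so $\|f_r-u^a(s,\cdot)\|_b\to0$. The function $c_\ell^{r,|r|\alpha}(s,\cdot)$ is a linear combination of $n$ such functions $f_r$. Its coefficients are entries of the inverse of a matrix that converges to the invertible matrix $[u^{\alpha_j}(s,o_i)]$. This proves (ii).
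\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bus}]
\emph{Step 1: the event $\Omega_\lambda$.} By Lemma \ref{lem:basis}(i), for each $\ell$ and $z$, the values at $(s,z)$ satisfy
\[
\epsilon\,c_\ell^{\alpha^1}\le\epsilon\,c_\ell^{\alpha^2}\le\dots\le\epsilon\,c_\ell^{\gamma^2}\le\epsilon\,c_\ell^{\gamma^1}.
\]
Hence the limits $c_\ell^-(s,z)=\lim_mc_\ell^{\alpha^m}(s,z)$ and $c_\ell^+(s,z)=\lim_mc_\ell^{\gamma^m}(s,z)$ exist and are ordered. By \eqref{eq:cramer} and Lemma \ref{lem:D}, they have the same law, so they are almost surely equal.

Let $\Omega_\lambda$ be the subset of $\Omega_0$ on which $c_\ell^-(s,z)=c_\ell^+(s,z)$ for Lebesgue-almost every $z$, for all $\ell$ and all choices of the base time $s\in\Z$. By Fubini's theorem it has probability one. Since $\alpha^m$ and $\gamma^m$ are Borel in $\lambda$, the set $\{(\lambda,\omega):\omega\in\Omega_\lambda\}$ is jointly measurable. On $\Omega_\lambda$, dominated convergence shows that $c_\ell^{\alpha^m}(s,\cdot)$ and $c_\ell^{\gamma^m}(s,\cdot)$ both converge to $c_\ell^-(s,\cdot)$ in every norm $\|\cdot\|_b$.

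\emph{Step 2: convergence.} Work on $\Omega_\lambda$, and let $r_k,\by^k$ be as in (i). By \eqref{eq:trap} and Lemma \ref{lem:basis}(i), for large $k$ the function $c_\ell^{r_k,\by^k}(s,\cdot)$ lies pointwise between $c_\ell^{r_k,|r_k|\alpha^m}(s,\cdot)$ and $c_\ell^{r_k,|r_k|\gamma^m}(s,\cdot)$. By Lemma \ref{lem:basis}(ii), with all functions evaluated at time $s$,
\[
\limsup_{k\to\infty}\big\|c_\ell^{r_k,\by^k}-c_\ell^-\big\|_b\le\big\|c_\ell^{\alpha^m}-c_\ell^-\big\|_b+\big\|c_\ell^{\gamma^m}-c_\ell^-\big\|_b.
\]
The right side tends to $0$ as $m\to\infty$.

For $t>s$, set $c_\ell^-(t,x)=\int Z(t,x|s,z)c_\ell^-(s,z)\,dz$. By (Z2), for each compact subset of $(s,\infty)\times\R$ there is $b>0$ such that $Z(t,x|s,z)\le Ce^{-bz^2}$ for all $(t,x)$ in that set and all $z$. Therefore $c_\ell^{r_k,\by^k}\to c_\ell^-$ and $c_\ell^{\alpha^m}\to c_\ell^-$ locally uniformly on $(s,\infty)\times\R$. By \eqref{eq:detc},
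\begin{equation}\label{eq:Bs}
\lim_{k\to\infty}\frac{K(t,\bx|r_k,\by^k)}{K(s,\bo|r_k,\by^k)}=\lim_{m\to\infty}\frac{D^{\alpha^m}(t,\bx)}{D^{\alpha^m}(s,\bo)}=\det\big[c_\ell^-(t,x_i)\big]=:B_s(t,\bx),
\end{equation}
locally uniformly on $(s,\infty)\times\W$.

\emph{Step 3: positivity and evolution.} By \eqref{eq:CB},
\[
B_s(t,\bx)=\int_\W K(t,\bx|s,\bz)\det\big[c_\ell^-(s,z_i)\big]\,d\bz.
\]
The determinant in the integrand equals $\lim_mD^{\alpha^m}(s,\bz)/D^{\alpha^m}(s,\bo)$, so it is nonnegative. For $\bz\ge\bo$ this sequence is positive and nondecreasing, by Lemma \ref{lem:mono} and \eqref{eq:Dlim}. Hence $B_s>0$.

For negative integers $s$ and $t>s$, define $B^\lambda(t,\bx)=B_s(t,\bx)/B_s(0,\bo)$. By \eqref{eq:Bs}, this does not depend on $s$, and (i) holds. The last display and the Chapman--Kolmogorov equation give (ii).

\emph{Step 4: the law.} By \eqref{eq:Bs}, $B^\lambda(0,\cdot)$ is the locally uniform limit of $D^{\alpha^m}(0,\cdot)/D^{\alpha^m}(0,\bo)$. It is thus jointly measurable in $(\lambda,\omega)$, and it has law $P_\lambda$ by Lemma \ref{lem:D}. By (i), $B^\lambda(t,\cdot)/B^\lambda(t,\bo)$ is the limit of $K(t,\cdot|r_k,\by^k)/K(t,\bo|r_k,\by^k)$. This gives the measurability in (iii), and translation invariance of the noise shows that the law does not depend on $t$.
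\end{proof}

\section{Classification of stationary measures}\label{sec:class}

\subsection{Eternal solutions and their directions}
Fix $\omega\in\Omega_0$. An \emph{eternal solution} is a Borel function $\Phi:\Z\times\W\to(0,\infty)$ with $\Phi(0,\bo)=1$ and $\Phi(t,\cdot)=K_{s,t}\Phi(s,\cdot)$ for all integers $s<t$. For non-integer $r$, put $\Phi(r,\cdot)=K_{\lfloor r\rfloor,r}\Phi(\lfloor r\rfloor,\cdot)$. This function is finite almost everywhere, and the evolution equation then holds for all real times.

By the Kolmogorov extension theorem, there is a $\W$-valued process $(X_r)_{r<0}$, with law $Q^\Phi$ and expectation $E^\Phi$, such that for $0>r_1>\dots>r_m$ the vector $(X_{r_1},\dots,X_{r_m})$ has density
\begin{equation}\label{eq:Q}
K(0,\bo|r_1,\bz^1)\,K(r_1,\bz^1|r_2,\bz^2)\cdots K(r_{m-1},\bz^{m-1}|r_m,\bz^m)\,\Phi(r_m,\bz^m).
\end{equation}
It is a Markov process run backward in time. We will not need any path regularity.

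\begin{proposition}\label{prop:dir}
Let $\omega\in\Omega_0$ and let $\Phi$ be an eternal solution.
\begin{enumerate}[label={\rm(\roman*)}]
\item The limit $\Lambda=\lim_{k\to\infty}X_{-k}/k\in\cW$, taken over integers $k$, exists $Q^\Phi$-almost surely. Moreover, $X_r/|r|\to\Lambda$ in $Q^\Phi$-probability as $r\to-\infty$ through the reals.
\item If $Q^\Phi(\Lambda=\lambda)=1$ and $\omega\in\Omega_\lambda$, then $\Phi=B^\lambda$ on $\Z\times\W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r_k\downarrow-\infty$ be a strictly decreasing sequence of negative reals that contains all negative integers. For $t\in\Z$, $\bx\in\W$, and $r_k<t$, set
\[
M_k(t,\bx)=\frac{K(t,\bx|r_k,X_{r_k})}{K(0,\bo|r_k,X_{r_k})}.
\]
By \eqref{eq:Q}, given $(X_{r_j})_{j>k}$ with $X_{r_{k+1}}=\by$, the variable $X_{r_k}$ has density
\[
\bz\mapsto\frac{K(0,\bo|r_k,\bz)K(r_k,\bz|r_{k+1},\by)}{K(0,\bo|r_{k+1},\by)}.
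\]
Therefore $M_k(t,\bx)$ is a reverse martingale, and its mean is $\Phi(t,\bx)$. It converges almost surely and in $L^1$ to a finite limit $M(t,\bx)$. Work on the event where this convergence holds for $t=0$ and all $\bx\in\W\cap\Z^n$.

Suppose that the last coordinate of $X_{r_k}/|r_k|$ tends to $\infty$ along a subsequence. By Lemma \ref{lem:edge}, the one-path case of Lemma \ref{lem:mono}, and (U1),
\[
M(0,\bo+\be_n)\ge\frac{u^a(0,n+1)}{u^a(0,n)}\qquad\text{for every }a\in\Z.
\]
This contradicts \eqref{eq:unbdd}. The same argument with $\bo-\be_1$ shows that the first coordinate is bounded below. The coordinates are ordered, so $X_{r_k}/|r_k|$ is a bounded sequence. By Lemma \ref{lem:read}, each of its limit points is determined by $M(0,\cdot)$, so it converges. The limit is $\Lambda$ because the sequence contains the negative integers. Every sequence of reals tending to $-\infty$ has a subsequence contained in such a sequence $(r_k)$. This proves (i).

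Under the hypotheses of (ii), Theorem \ref{thm:bus}(i) gives $M(t,\bx)=B^\lambda(t,\bx)$ almost surely. Taking expectations, $\Phi(t,\bx)=B^\lambda(t,\bx)$.
\end{proof}

\subsection{Shifting the noise}
Let $g$ be a bounded Borel function on $\R^2$ with compact support, and put $\cE(g)=\exp(\xi(g)-\|g\|_{L^2}^2/2)$. By the Cameron--Martin theorem, the law of $\xi+g$ has density $\cE(g)$ with respect to the law of $\xi$. So $Z$ and $K$, viewed as measurable functions of the noise, can be evaluated at $\xi+g$. Call the results $Z^g$ and $K^g$. The next lemma is the Feynman--Kac formula in series form.

\begin{lemma}\label{lem:dyson}
Let $G(r,\bz)=\sum_ig(r,z_i)$. For fixed $s<t$ and $\bx,\by\in\W$, almost surely,
\begin{multline}\label{eq:dyson}
K^g(t,\bx|s,\by)=\sum_{m\ge0}\ \int_{t>r_1>\dots>r_m>s}\int_{\W^m}K(t,\bx|r_1,\bz^1)\,G(r_1,\bz^1)\,K(r_1,\bz^1|r_2,\bz^2)\\
\cdots G(r_m,\bz^m)\,K(r_m,\bz^m|s,\by)\prod_{j=1}^m d\bz^j\,dr_j,
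\end{multline}
where the term with $m=0$ is $K(t,\bx|s,\by)$.
\end{lemma}

\begin{proof}
By the Chapman--Kolmogorov equation, the $m$th term with $G$ replaced by $|G|$ is at most $K(t,\bx|s,\by)\,(\|G\|_\infty(t-s))^m/m!$. This bound justifies the rearrangements below.

First let $n=1$. Both sides of \eqref{eq:dyson} are in $L^2$. For the left side, this is because $\E[(Z^g)^2]=\E[Z^2\cE(g)]<\infty$. The variables $\cE(h)$, with $h$ bounded and compactly supported, span a dense subspace of $L^2(\sigma(\xi))$, so it suffices to compare inner products with them. From the chaos series,
\[
\E[Z(t,x|s,y)\cE(h)]=p^h(t,x|s,y):=\rho(t-s,x-y)\,E\Big[\exp\int_s^th(r,b_r)\,dr\Big],
\]
where $b$ is a Brownian bridge from $(s,y)$ to $(t,x)$. For the left side, the Cameron--Martin theorem gives $\E[Z^g\cE(h)]=\E[Z^{g+h}]=p^{g+h}$. On the right side, the factors $Z$ depend on disjoint time intervals, and $\cE(h)$ factors over these intervals. The inner product is therefore the same series with $Z$ replaced by $p^h$. Expanding $\exp\int_s^tg(r,b_r)\,dr$ in powers of $g$ shows that this series also equals $p^{g+h}$.

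For general $n$, multiply the $n$ series for $Z^g(t,x_i|s,y_i)$. Split the time integrals according to the relative order of all the time variables, and use (Z1) to insert a space variable for every path at every one of these times. The result is the series \eqref{eq:dyson} with $\W$ replaced by $\R^n$ and $K$ replaced by the product kernel $\prod_iZ(t,x_i|s,y_i)$. Now antisymmetrize in $\by$. For any antisymmetric function $F$,
\[
\int_{\R^n}\prod_iZ(r,x_i|r',z_i)\,G(r',\bz)F(\bz)\,d\bz=\int_\W\det[Z(r,x_i|r',z_j)]\,G(r',\bz)F(\bz)\,d\bz,
\]
because $G$ is symmetric. The right side is again antisymmetric in $\bx$. Applying this identity $m$ times gives \eqref{eq:dyson}.
\end{proof}

\subsection{A stationary solution has only one direction}
Let $\nu$ be stationary. By the Kolmogorov extension theorem, we can construct the noise $\xi$ together with $\cX$-valued variables $(\Phi_m)_{m\in\Z}$ such that, for every $m$,
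\begin{itemize}
\item $\Phi_m$ has law $\nu$, and $\Phi_{m+1}=K_{m,m+1}\Phi_m/K_{m,m+1}\Phi_m(\bo)$ almost surely;
\item the $\sigma$-algebra $\cG_m$ generated by $(\Phi_j)_{j\le m}$ and the noise before time $m$ is independent of the noise after time $m$.
\end{itemize}
Multiplying each $\Phi_m$ by a positive random constant gives an eternal solution $\Phi$ with $\Phi(0,\cdot)=\Phi_0$. Let $\pi$ be the law of $\Lambda$ under $Q^\Phi$. This is a random probability measure on $\cW$, and we write $\pi(F)=\int F\,d\pi$.

For a positive integer $m$, let $\pi_m(\by,\cdot)$ be the conditional law of $\Lambda$ given $X_{-m}=\by$. To be specific, it is computed from the Markov chain started at $\by$ at time $-m$ whose transition density from time $j$ to time $j-1$ is
\[
(\bz,\bz')\mapsto\frac{K(j,\bz|j-1,\bz')\Phi_{j-1}(\bz')}{K_{j-1,j}\Phi_{j-1}(\bz)},\qquad j\le-m,
\]
with the convention that $\Lambda=0$ when the limit does not exist. These densities are $\cG_{-m}$-measurable, and hence so is the kernel $\pi_m$. By \eqref{eq:Q},
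\begin{equation}\label{eq:pi}
\pi=\frac{\int_\W K(0,\bo|-m,\by)\,\pi_m(\by,\cdot)\,\Phi_{-m}(\by)\,d\by}{\int_\W K(0,\bo|-m,\by)\,\Phi_{-m}(\by)\,d\by}.
\end{equation}

\begin{proposition}\label{prop:point}
Almost surely, $\pi$ is a point mass.
\end{proposition}

\begin{proof}
Fix a continuous, compactly supported $\theta:\R\to\R$ and let $\Gamma(\bv)=\sum_i\theta(v_i)$. For $T\in\{2^k:k\in\N\}$, define
\[
g_T(r,z)=T^{-1}\,\mathbf 1_{(-2T,-T)}(r)\,\theta(z/|r|).
\]
These functions have disjoint supports, and $\|g_T\|_{L^2}^2=\frac32\|\theta\|_{L^2}^2$ for every $T$. Let $H=\pi(\Gamma)$. Let $H_T$ be the quantity obtained by integrating $\Gamma$ against the right side of \eqref{eq:pi}, with $m=2T$ and with $K$ replaced by $K^{g_T}$. Both $H$ and $H_T$ are bounded by $\|\Gamma\|_\infty$. We compute $\lim_T\E[H_T]$ in two ways.

\emph{First computation.} The pair $(\pi_{2T},\Phi_{-2T})$ is independent of the noise after time $-2T$, and $g_T$ vanishes before that time. The Cameron--Martin theorem, applied conditionally on $\cG_{-2T}$, gives
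\[
\E[H_T]=\E[H\,\cE(g_T)].
\]
The variables $\cE(g_T)-1$ are independent and identically distributed, with mean zero and finite variance. By Bessel's inequality, $\E[H(\cE(g_T)-1)]\to0$. Thus
\begin{equation}\label{eq:first}
\lim_{T\to\infty}\E[H_T]=\E[\pi(\Gamma)].
\end{equation}

\emph{Second computation.} By Fubini's theorem, almost surely \eqref{eq:dyson} holds for $K^{g_T}(0,\bo|-2T,\by)$, for all $T$ and almost every $\by$. Substitute it into the definition of $H_T$, and use \eqref{eq:Q} and the Markov property. This gives $H_T=S_T(\Gamma)/S_T(1)$, where
\[
S_T(F)=\sum_{m\ge0}\frac1{m!\,T^m}\int_{(-2T,-T)^m}E^\Phi\Big[F(\Lambda)\prod_{j=1}^m\Gamma\Big(\frac{X_{r_j}}{|r_j|}\Big)\Big]\,dr_1\cdots dr_m.
\]
Since $\Gamma$ is bounded and continuous, Proposition \ref{prop:dir}(i) gives
\[
\sup_{r\le-T}E^\Phi\big|\Gamma(X_r/|r|)-\Gamma(\Lambda)\big|\to0\qquad\text{as }T\to\infty.
\]
For bounded $F$, the $m$th term of $S_T(F)$ therefore converges to $\pi(F\Gamma^m)/m!$, and it is bounded by $\|F\|_\infty\|\Gamma\|_\infty^m/m!$. So $S_T(F)\to\pi(Fe^\Gamma)$ almost surely. By bounded convergence,
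\begin{equation}\label{eq:second}
\lim_{T\to\infty}\E[H_T]=\E\Big[\frac{\pi(\Gamma e^\Gamma)}{\pi(e^\Gamma)}\Big].
\end{equation}

Subtracting \eqref{eq:first} from \eqref{eq:second}, we obtain
\[
\E\Big[\frac{\operatorname{Cov}_\pi(\Gamma,e^\Gamma)}{\pi(e^\Gamma)}\Big]=0.
\]
The exponential function is strictly increasing, so this covariance is nonnegative and vanishes only if $\Gamma$ is $\pi$-almost surely constant. Let $\theta$ run through a countable set that is dense in $C_c(\R)$ for the supremum norm. We conclude that, almost surely, the measure $\sum_i\delta_{\Lambda_i}$ is constant under $Q^\Phi$. The coordinates of $\Lambda$ are ordered, so this measure determines $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Theorem \ref{thm:bus}(ii) and (iii), each $P_\lambda$ is invariant under the evolution for all positive times. The same is then true of every mixture.

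Conversely, let $\nu$ be stationary. By Proposition \ref{prop:point}, $\pi=\delta_{\lambda^*}$ for a $\cW$-valued random variable $\lambda^*$. The weights in \eqref{eq:pi} are strictly positive, so $\pi_m(\by,\cdot)=\delta_{\lambda^*}$ for almost every $\by$. Hence $\lambda^*$ is almost surely equal to a $\cG_{-m}$-measurable variable, and so it is independent of the noise after time $-m$. This holds for every $m$, so $\lambda^*$ is independent of $\xi$.

The set $\{(\lambda,\omega):\omega\in\Omega_\lambda\}$ is jointly measurable, and each $\Omega_\lambda$ is a full probability event determined by $\xi$. By independence and Fubini's theorem, $\Omega_{\lambda^*}$ occurs almost surely. Proposition \ref{prop:dir}(ii) now gives $\Phi_0=B^{\lambda^*}(0,\cdot)$. Using independence once more, $\nu=\int P_\lambda\,\mathfrak m(d\lambda)$, where $\mathfrak m$ is the law of $\lambda^*$.

By Theorem \ref{thm:bus} and Lemma \ref{lem:read}, $P_\lambda$-almost every $\Psi\in\cX$ satisfies
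\[
\lim_{R\to\infty}R^{-1}\log\Psi(\bo+R\bv)=\lambda\cdot\bv\qquad\text{for all }\bv\in\W\cap\N^n,
\]
with $R$ running through the integers. So there is a Borel map $\cX\to\cW$ that equals $\lambda$ almost surely under $P_\lambda$, for every $\lambda$. It follows that the $P_\lambda$ are mutually singular and that $\mathfrak m$ is the image of $\nu$ under this map. Thus $\mathfrak m\mapsto\nu$ is an affine bijection onto the set of stationary measures, and the extreme points correspond to the point masses.
\end{proof}

\section{Basins of attraction}\label{sec:basin}

We need one tail bound to supplement (U3).

\begin{lemma}\label{lem:tail}
Almost surely, for all $t,\mu\in\N$ there is $C<\infty$ such that
\[
\int_\R Z(t,0|r,y)e^{\mu|y|}\,dy\le Ce^{\mu^2|r|/2}\qquad\text{for all }r<0.
\]
\end{lemma}

\begin{proof}
Fix $t$ and $\mu\in\Z$, and let
\[
N_r=e^{-\mu^2(t-r)/2}\int_\R Z(t,0|r,y)e^{\mu y}\,dy.
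\]
By (Z1), independence of the noise on disjoint time intervals, and $\E Z=\rho$, this is a nonnegative martingale of mean one as $r$ decreases. By Doob's inequality, its supremum over rational $r<0$ is almost surely finite. Continuity of $Z$ and Fatou's lemma extend the bound to all $r<0$. Now add the bounds for $\mu$ and $-\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basin}]
Work on the intersection of $\Omega_\lambda$ with the event of Lemma \ref{lem:tail}. Let $\varphi$ and $f$ be as in the statement, and write
\[
J(\bv)=\varphi(\bv)-\frac{|\bv|^2}2-\frac n{24}.
\]

\emph{Step 1: a lower bound.} Let $\bv\in\W\cap\Q^n$. By \eqref{eq:Dlim} and Lemma \ref{lem:D}(i), for all large $|r|$ and all $\by\in|r|\bv+[0,1]^n$,
\[
K(0,\bo|r,\by)\ge\tfrac12D^{\bv}(0,\bo)\prod_jZ(0,0|r,y_j).
\]
Together with (U3) and \eqref{eq:flow}, this gives $\liminf|r|^{-1}\log K_{r,0}f(\bo)\ge J(\bv)$. Such $\bv$ are dense in $\cW$, so
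\begin{equation}\label{eq:lower}
\liminf_{r\to-\infty}|r|^{-1}\log K_{r,0}f(\bo)\ge J(\lambda).
\end{equation}

\emph{Step 2: other directions are negligible.} Let $\mathcal C\subset\R\times\W$ be a compact set containing $(0,\bo)$. Choose $s$ smaller than every time occurring in $\mathcal C$, and $t'\in\N$ larger than every such time. By (Z2), $Z(t,x_i|s,z)\le CZ(t',0|s,z)$ for all $(t,\bx)\in\mathcal C$, all $i$, and all $z\in\R$. By (Z1), the same inequality holds with $s$ replaced by any $r<s$, with the same constant. Expanding the determinant,
\begin{equation}\label{eq:Kup}
\sup_{(t,\bx)\in\mathcal C}K(t,\bx|r,\by)\le C\prod_jZ(t',0|r,y_j)\qquad\text{for all }r<s,\ \by\in\W.
\end{equation}

Fix $\delta>0$ and let $A_r=\{\by\in\W:|\by/|r|-\lambda|>\delta\}$. The function $J$ is continuous, tends to $-\infty$ at infinity, and has a unique maximizer. So there is $\eta>0$ such that $J(\bv)\le J(\lambda)-\eta$ whenever $|\bv-\lambda|\ge\delta$. We bound the integral of $f(\by)\prod_jZ(t',0|r,y_j)$ over $A_r$ in two parts.

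By \eqref{eq:fup}, $f(\by)\le Ce^{\mu\sum_j|y_j|}$ for some $\mu\in\N$. By Lemma \ref{lem:tail} with $\mu+1$ in place of $\mu$, the set $\{\max_j|y_j|>L|r|\}$ contributes at most
\[
C\exp\big(|r|(n(\mu+1)^2/2-L)\big).
\]
Fix $L$ so large that $n(\mu+1)^2/2-L\le J(\lambda)-\eta$. On the rest of $A_r$, (U3) and \eqref{eq:fup} bound the integrand by $\exp(|r|(J(\lambda)-\eta)+o(|r|))$, and this region has volume at most $(2L|r|)^n$. Combining these bounds with \eqref{eq:lower} and \eqref{eq:Kup},
\begin{equation}\label{eq:bad}
\lim_{r\to-\infty}\ \sup_{(t,\bx)\in\mathcal C}\frac{\int_{A_r}K(t,\bx|r,\by)f(\by)\,d\by}{K_{r,0}f(\bo)}=0.
\end{equation}

\emph{Step 3: conclusion.} Theorem \ref{thm:bus}(i) holds along all sequences with direction $\lambda$. Therefore
\[
\lim_{\delta\downarrow0}\ \limsup_{r\to-\infty}\ \sup_{\by\in\W\setminus A_r}\ \sup_{(t,\bx)\in\mathcal C}\Big|\frac{K(t,\bx|r,\by)}{K(0,\bo|r,\by)}-B^\lambda(t,\bx)\Big|=0.
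\]
The ratio $K_{r,t}f(\bx)/K_{r,0}f(\bo)$ is the average of $K(t,\bx|r,\by)/K(0,\bo|r,\by)$ under the probability density $K(0,\bo|r,\by)f(\by)/K_{r,0}f(\bo)$. By \eqref{eq:bad}, both the mass of $A_r$ and its contribution to this average tend to zero, uniformly on $\mathcal C$. The almost sure convergence follows.

Finally, $K_{0,t}f$ and $K_{-t,0}f$ have the same law, which gives the convergence in distribution.
\end{proof}

\end{document}
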